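\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{A short construction of entire reparametrizations of translation flows with countable Lebesgue spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short and self-contained proof of the theorem of Abdedou, Fayad and Kessi that a minimal translation flow on $\T^5$ can have an entire reparametrization with countable Lebesgue spectrum. The method works on $\T^d$ for every $d\geq 3$.
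\end{abstract}

\section{Introduction}

The following question goes back to Kolmogorov's address \cite{Kicm}: {\it can an analytic change of speed turn a quasi-periodic motion into a flow with Lebesgue spectrum?} Abdedou, Fayad and Kessi \cite{AFK} answered it positively on $\T^5$, where $\T=\R/\Z$. Their theorem is the case $d=5$ of the next statement, of which we give an elementary proof.

\begin{theorem}\label{main}
For every $d\geq3$ there is a minimal translation flow on $\T^d$, of frequency $\omega=(\alpha,1)$, with the following property. For all $R,\epsilon>0$ there is a real entire function $\Phi$, strictly positive on $\T^d$, such that
$$|\Phi-1|<\epsilon\quad\text{on}\quad D_R=\{z\in\C^d:\ \max_j|\operatorname{Im}z_j|\leq R\},$$
and such that the flow of the vector field $\Phi\omega$ has Lebesgue spectrum with infinite multiplicity.
\end{theorem}

In our examples $1/\Phi$ is also entire and close to $1$, so it does not matter whether a reparametrization is described by its speed or by the inverse of its speed. The cases $d=3,4$ were left open in \cite{AFK}. The case $d=2$ is impossible, since smooth reparametrizations of translation flows of $\T^2$ are never mixing, by the work of Katok \cite{Ka} and Kochergin \cite{Ko}.

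Yoccoz \cite{Y} showed that the cancellations in Birkhoff sums that prevent mixing in dimension two can fail in higher dimension. He used two Liouville numbers whose denominators alternate. With such frequencies, Fayad \cite{F} obtained mixing analytic reparametrizations on $\T^3$: at each large time, the Birkhoff sums have a large derivative in one of two directions, except on a small bad set. Our flows are a variant of his.

The proof in \cite{AFK} follows the approach of Forni and Ulcigrai \cite{FU} and of Fayad, Forni and Kanigowski \cite{FFK}. It uses four Liouville numbers, so that three directions are stretched at each time and the bad set is small enough. The rest of the space is partitioned into intervals, on which an estimate from \cite{FFK} yields square integrable correlations for coboundaries. The spectral type and the multiplicity then come from a criterion of \cite{FFK}, which requires further estimates for functions supported in thin flow-boxes.

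We need none of these tools, and we never estimate a correlation of the reparametrized flow. The proof rests on three observations.

First, a change of the time variable expresses spectral densities through oscillatory integrals on the torus, whose phase is a Birkhoff integral of the \emph{linear} flow. Away from the bad set, two integrations by parts make these integrals integrable in time. The densities are then continuous, and it is easy to see that they have no common zero.

Second, the bad sets of the successive time scales have summable measures. They can therefore be removed from the observable once and for all, by an infinite product of cut-offs. At a given scale, the earlier cut-offs have small derivatives, the next one is constant in the direction of stretch, and the remaining ones differ from $1$ on a negligible set. This is why one direction of stretch at a time is enough.

Third, the function $\Phi$ then needs only three variables. Fourier series in a fourth variable give infinitely many orthogonal invariant subspaces, hence infinite multiplicity.

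Several ingredients are classical for skew products over rotations (see the survey \cite{KL}). The decomposition along a circle goes back to Anzai \cite{A}. Integration by parts is used to obtain Lebesgue spectrum in \cite{ILR}, for instance. The use of characters to translate a spectral measure, as in Lemma \ref{lem.positive} below, is the idea behind Helson's purity law \cite{H}.

For $d\geq4$, and so for the theorem of \cite{AFK}, the proof is complete at the end of Section \ref{sec.ils}. It uses only the spectral theorem and elementary Fourier analysis. Section \ref{sec.more} is a complement that treats $d=3$ and also recovers the result for the particular flows studied in \cite{AFK}.

\section{Notation and definitions}

\begin{itemize}
\item We write $e(y)=e^{2\pi iy}$ and $\R^*=\R\setminus\{0\}$. For $k\in\Z^d$ we put $e_k(x)=e(k\cdot x)$ and $|k|=\sum_j|k_j|$. Haar measure on $\T^d$ is $dx$. Constants denoted by $C$, or implied by $O(\cdot)$, never depend on the point $x$, the time $t$ or the scale indices $n,m$.

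\item {\it Reparametrizations.} Let $\omega\in\R^d$ have rationally independent coordinates, and let $g$ be a smooth strictly positive function on $\T^d$. The flow $T^t$ of the vector field $\omega/g$ is determined by
\begin{equation}\label{eq.flow}
T^{\tau_s(x)}x=x+s\omega,\qquad \tau_s(x)=\int_0^s g(x+s'\omega)\,ds'.
\end{equation}
It preserves $d\mu=g\,dx$. It is ergodic because it has the same orbits and the same null sets as the translation flow.

\item {\it Spectral measures.} For $f,f'\in L^2(\mu)$, the measure $\sigma_{f,f'}$ on $\R$ is defined by
$$\langle f\circ T^t,f'\rangle_{L^2(\mu)}=\int_\R e(\lambda t)\,d\sigma_{f,f'}(\lambda).$$
The spectrum of the flow always refers to the space $L^2_0(\mu)$ of functions of zero mean.

\item {\it Twisted correlations.} For bounded Borel functions $u,v$ on $\T^d$ we set
$$c_{u,v}(t,\lambda)=\int_{\T^d}u(x+t\omega)\,\overline{v(x)}\,e(-\lambda\tau_t(x))\,dx .$$
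This is a continuous function of $(t,\lambda)$, since translations act continuously on $L^2$. We say that $c_{u,v}$ \emph{decays} if for every compact set $K\subset\R^*$ there is a constant $C_K$ such that
\begin{equation}\label{eq.decay}
|c_{u,v}(t,\lambda)|\leq C_K(1+|t|)^{-3/2}\qquad\text{for all } t\in\R,\ \lambda\in K.
\end{equation}
\end{itemize}

\section{The construction and the main estimates}

\subsection{The frequency vector}

Let $q_1=2$ and $q_{n+1}=2^{q_n^3}$. Put $j(n)=1$ for odd $n$ and $j(n)=2$ for even $n$, and define
$$\alpha_1=\sum_{n\text{ odd}}\frac1{q_n},\qquad \alpha_2=\sum_{n\text{ even}}\frac1{q_n}.$$
The partial sum of $\alpha_{j(n)}$ that ends with $1/q_n$ equals $p_n/q_n$, where $p_n$ is odd and $0<p_n<q_n$. Moreover
\begin{equation}\label{eq.approx}
0<\alpha_{j(n)}-p_n/q_n\leq 2/q_{n+2}.
\end{equation}

\begin{lemma}\label{lem.arith}
Let $n\geq2$, and let $k\in\Z^3$ satisfy $k_{j(n)}\neq0$ and $|k|<q_n/q_{n-1}$. Then
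$$|k_1\alpha_1+k_2\alpha_2+k_3|\geq 1/(2q_n).$$
\end{lemma}

\begin{proof}
Replace $\alpha_{j(n)}$ by $p_n/q_n$ and $\alpha_{j(n-1)}$ by $p_{n-1}/q_{n-1}$. By \eqref{eq.approx}, the error is at most $2q_n/q_{n+1}\leq1/(2q_n)$. The result is a fraction with denominator $q_n$, whose numerator is congruent to $k_{j(n)}p_n$ modulo $q_n/q_{n-1}$. This modulus is a power of $2$ larger than $|k_{j(n)}|$, and $p_n$ is odd. So the numerator is not zero.
\end{proof}

In particular $\alpha_1,\alpha_2,1$ are rationally independent. If $d\geq 4$, we choose any $\alpha_3,\ldots,\alpha_{d-1}$ that preserve the independence. The translation flow of frequency $\omega=(\alpha_1,\ldots,\alpha_{d-1},1)$ is then minimal.

\subsection{The reparametrizing function}\label{sec.function}

Define $\nu_n\in\Z^d$ by $\nu_n\cdot x=q_nx_{j(n)}-p_nx_d$. Given $n_0\geq1$, let
$$a_n=e^{-nq_n},\qquad h(x)=\sum_{n\geq n_0}a_n\cos(2\pi\nu_n\cdot x),\qquad g=e^h,\qquad \Phi=1/g=e^{-h}.$$
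On $D_R$ the $n$-th term of $h$ is bounded by $a_ne^{4\pi Rq_n}=e^{(4\pi R-n)q_n}$. Hence $h$ is entire, and it tends to $0$ uniformly on each $D_R$ as $n_0\to\infty$. To prove Theorem \ref{main}, it remains to find the spectrum of the flow \eqref{eq.flow} for an arbitrary fixed $n_0$.

\subsection{Alternating stretch}

We collect the properties of the construction that enter the estimates.

\begin{definition}\label{def.stretch}
A pair $(\omega,g)$ as in \eqref{eq.flow} has \emph{alternating stretch} if there are vectors $\nu_n\in\Z^d$, indices $j(n)$, and positive numbers $q_n\to\infty$ and $a_n$ such that, with $t_n=a_n^{-10}$, the following holds for all large $n$.
\begin{enumerate}
\item[(S1)] $q_n^3\leq a_n^{-1}$ and $t_n^4\leq q_{n+1}$.
\item[(S2)] $q_n\leq|\nu_n|\leq2q_n$, \ $|\nu_n\cdot\omega|\leq 1/(q_nt_{n+1})$, and $\nu_{n+1}\cdot x$ does not depend on $x_{j(n)}$.
\item[(S3)] If $t_n\leq|t|\leq t_{n+1}$ and $|\sin(2\pi\nu_n\cdot x)|\geq q_n^{-1/2}$, then $|\partial_{x_{j(n)}}\tau_t(x)|\geq a_n|t|$.
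\end{enumerate}
\end{definition}

\begin{proposition}\label{prop.stretch}
The pair $(\omega,g)$ constructed above has alternating stretch.
\end{proposition}

\subsection{Integrable decay of twisted correlations}

Let $(\omega,g)$ be any pair with alternating stretch. Take $N$ so large that (S1)--(S3) hold and $q_n\geq2$ for all $n\geq N$. By (S1), from this index on we have $q_{n+1}\geq 2q_n$, and $t_n$ increases to infinity.

Fix a smooth function $\chi:\R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Define
$$\chi_m(x)=\chi\big(q_m^{1/2}\sin(2\pi\nu_m\cdot x)\big),\qquad w_N=\prod_{m\geq N}\chi_m .$$
The map $x\mapsto\nu_m\cdot x$ sends Haar measure on $\T^d$ to Haar measure on $\T$, so the set $\{\chi_m\neq1\}$ has measure $O(q_m^{-1/2})$. Summing over $m\geq n$, we get
\begin{equation}\label{eq.tail}
\int_{\T^d}(1-w_n)\,dx\leq Cq_n^{-1/2}\qquad\text{for all } n\geq N.
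\end{equation}
We take $N$ large enough that $w_N$ is not zero in $L^2$, and we write $w=w_N$.

\begin{proposition}\label{prop.decay}
The twisted correlation $c_{w,w}$ decays.
\end{proposition}

\section{Stretch of the Birkhoff integrals. Proof of Proposition \ref{prop.stretch}}

Let $n$ be large. Condition (S1) reads $q_n^3\leq e^{nq_n}$ and $e^{40nq_n}\leq2^{q_n^3}$, which are clear. By \eqref{eq.approx} and (S1),
$$t_{n+1}|\nu_n\cdot\omega|\leq 2q_nq_{n+2}^{-3/4}\leq 1/q_n,$$
and the rest of (S2) holds by the definition of $\nu_n$.

To prove (S3), write $\partial=\partial_{x_{j(n)}}$ and $g=Ge^r$, where $r=\sum_{m\geq n}a_m\cos(2\pi\nu_m\cdot x)$. We have
$$r=O(a_n),\qquad \partial r=-2\pi a_nq_n\sin(2\pi\nu_n\cdot x)+O(a_n),\qquad \partial G=O(1).$$
Therefore
\begin{equation}\label{eq.dg}
\partial g=e^r\partial G+g\,\partial r=\partial G-2\pi a_nq_n\sin(2\pi\nu_n\cdot x)\,g+O(a_n).
\end{equation}

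We first check that $\partial G$ averages out along orbits. Take $R=nq_{n-1}$. The trigonometric polynomial $h-r$ is bounded on $D_R$ by $e^{4\pi nq_{n-1}^2}\leq q_n$. By Cauchy's estimate, the Fourier coefficients of $G=e^{h-r}$ satisfy $|\widehat G(k)|\leq e^{q_n-2\pi R|k|}$. Hence
$$\sum_k|k||\widehat G(k)|\leq Ce^{q_n},\qquad \sum_{|k|\geq q_n/q_{n-1}}|k||\widehat G(k)|\leq Ce^{q_n-\pi nq_n}\leq Ca_n .$$
The frequencies $k$ that occur in $\partial G$ involve only the coordinates $1,2,d$, and they have $k_{j(n)}\neq0$. For those with $|k|<q_n/q_{n-1}$, Lemma \ref{lem.arith} gives $|\int_0^te(sk\cdot\omega)\,ds|\leq q_n$. For the others we bound this integral by $|t|$. Thus, for $|t|\geq t_n$,
\begin{equation}\label{eq.past}
\Big|\int_0^t\partial G(x+s\omega)\,ds\Big|\leq Cq_ne^{q_n}+Ca_n|t|=O(a_n|t|).
\end{equation}

Now let $t_n\leq|t|\leq t_{n+1}$. By (S2), the sine in \eqref{eq.dg} varies by $O(1/q_n)$ along the orbit segment from $x$ to $x+t\omega$. Integrating \eqref{eq.dg} along this segment and using \eqref{eq.past}, we find
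$$\partial\tau_t(x)=-2\pi a_nq_n\sin(2\pi\nu_n\cdot x)\,\tau_t(x)+O(a_n|t|).$$
If $|\sin(2\pi\nu_n\cdot x)|\geq q_n^{-1/2}$, this is at least $(2\pi q_n^{1/2}\min g-C)\,a_n|t|$ in absolute value. This proves (S3) for large $n$. \hfill$\Box$

\section{From stretch to spectral densities}\label{sec.ac}

In this section $(\omega,g)$ is any pair with alternating stretch.

\subsection{Two integrations by parts. Proof of Proposition \ref{prop.decay}}\label{sec.ibp}

Let $K\subset\R^*$ be compact and let $\lambda\in K$. Since $|c_{w,w}|\leq1$, we may assume that $t_n\leq|t|\leq t_{n+1}$ for some $n\geq N$. Write $\partial=\partial_{x_{j(n)}}$ and
$$A(x)=\prod_{m=N}^{n+1}\chi_m(x+t\omega)\chi_m(x).$$
By \eqref{eq.tail} and (S1),
\begin{equation}\label{eq.truncate}
\int|w(x+t\omega)w(x)-A(x)|\,dx\leq 2\int(1-w_{n+2})\,dx\leq Cq_{n+2}^{-1/2}\leq Ct^{-2}.
\end{equation}
So it is enough to estimate $\int A\,e(-\lambda\tau_t)\,dx$.

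By (S2) we have $\partial\chi_{n+1}=0$, while $|\partial\chi_m|\leq Cq_m^{3/2}$ and $|\partial^2\chi_m|\leq Cq_m^3$ for $m\leq n$. All the factors of $A$ are bounded by $1$, and $q_m$ grows at least geometrically. The product rule thus gives
\begin{equation}\label{eq.amplitude}
|A|+|\partial A|+|\partial^2A|\leq Cq_n^3\leq Ca_n^{-1}.
\end{equation}

Because $A$ contains the factor $\chi_n(x)$, condition (S3) applies on its support. So $b=t/\partial\tau_t$ is smooth near this support. As $\partial^2\tau_t$ and $\partial^3\tau_t$ are bounded by $\|g\|_{C^3}|t|$, on the support of $A$ we have
$$|b|\leq a_n^{-1},\qquad|\partial b|\leq Ca_n^{-2},\qquad|\partial^2b|\leq Ca_n^{-3}.$$
Together with \eqref{eq.amplitude}, this yields
$$|\partial(b\,\partial(bA))|\leq Ca_n^{-5}=Ct_n^{1/2}\leq C|t|^{1/2}.$$
Finally, $b\,\partial\big(e(-\lambda\tau_t)\big)=-2\pi i\lambda t\,e(-\lambda\tau_t)$. Integrating by parts twice on the torus, we obtain
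$$\int A\,e(-\lambda\tau_t)\,dx=\frac1{(2\pi i\lambda t)^2}\int\partial(b\,\partial(bA))\,e(-\lambda\tau_t)\,dx=O(|t|^{-3/2}),$$
uniformly in $\lambda\in K$. \hfill$\Box$

\subsection{A formula for the density, and absolute continuity}

\begin{lemma}\label{lem.density}
If $c_{u,v}$ decays, then the restriction of $\sigma_{u/g,\,v/g}$ to $\R^*$ has the continuous density
$$\rho_{u,v}(\lambda)=\int_\R c_{u,v}(s,\lambda)\,ds .$$
\end{lemma}

\begin{proof}
Continuity follows from dominated convergence. Let $\psi\in C_c^\infty(\R^*)$ and put $\widehat\psi(t)=\int\psi(\lambda)e(-\lambda t)\,d\lambda$. We use Fourier inversion and then, for each $x$, the substitution $t=\tau_s(x)$, for which $dt=g(x+s\omega)\,ds$:
\begin{align*}
\int\psi\,d\sigma_{u/g,\,v/g}
&=\int_{\T^d}\int_\R\widehat\psi(t)\,\frac ug(T^tx)\,\overline{v(x)}\,dt\,dx\\
&=\int_{\T^d}\int_\R\widehat\psi(\tau_s(x))\,u(x+s\omega)\,\overline{v(x)}\,ds\,dx\\
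&=\int_\R\int_\R\psi(\lambda)\,c_{u,v}(s,\lambda)\,d\lambda\,ds .
\end{align*}
Fubini's theorem applies because $\widehat\psi$ decreases rapidly and $|\tau_s|\geq|s|\min g$. By \eqref{eq.decay} the last two integrals can also be exchanged, which gives $\int\psi\rho_{u,v}\,d\lambda$.
\end{proof}

For $k\in\Z^d$ let $f_k=e_kw/g$. By definition,
$$c_{e_kw,\,e_kw}(t,\lambda)=e(tk\cdot\omega)\,c_{w,w}(t,\lambda).$$
By Proposition \ref{prop.decay} and Lemma \ref{lem.density}, the spectral measure of $f_k$ has on $\R^*$ the density
\begin{equation}\label{eq.rho}
\rho_k(\lambda)=\int_\R e(tk\cdot\omega)\,c_{w,w}(t,\lambda)\,dt\geq0 .
\end{equation}

\begin{corollary}\label{cor.ac}
The flow $T^t$ has absolutely continuous spectrum.
\end{corollary}

\begin{proof}
Let $E\subset\R^*$ be a Borel set of zero Lebesgue measure. Its spectral projection annihilates $e_kw_N/g$ for all $k$ and all large $N$. By \eqref{eq.tail}, $w_N\to1$ in $L^2$, so the projection annihilates every $e_k/g$. These functions span a dense subspace, so the projection is zero. By ergodicity, the spectral projection of $\{0\}$ vanishes on $L^2_0(\mu)$.
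\end{proof}

\section{Lebesgue spectrum with infinite multiplicity}\label{sec.ils}

\subsection{The densities have no common zero}

\begin{lemma}\label{lem.positive}
Assume that $(\omega,g)$ has alternating stretch. Let $Z\subset\Z^d$ be such that $\{k\cdot\omega:k\in Z\}$ is dense in $\R$. Then for every $\lambda\in\R^*$ there is $k\in Z$ with $\rho_k(\lambda)>0$.
\end{lemma}

\begin{proof}
The function $t\mapsto c_{w,w}(t,\lambda)$ is continuous and integrable, and its value at $0$ is $\int w^2dx>0$. Its Fourier transform is therefore continuous and not identically zero. By \eqref{eq.rho}, the numbers $\rho_k(\lambda)$, $k\in Z$, are the values of this transform on a dense set. So they do not all vanish.
\end{proof}

\subsection{Proof of Theorem \ref{main} for $d\geq4$}

Consider the flow of Section \ref{sec.function}. By Proposition \ref{prop.stretch} and Corollary \ref{cor.ac}, its spectrum is absolutely continuous.

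The functions $g$ and $w$ do not depend on $x_3$. For $l\in\Z$, let $H_l\subset L^2(\mu)$ be the space of functions $e(lx_3)F(x)$ with $F$ independent of $x_3$. Translations in $x_3$ preserve $\mu$ and commute with $T^t$. So the closed subspaces $H_l$ are pairwise orthogonal and invariant under the flow, and $H_l\subset L^2_0(\mu)$ for $l\neq0$.

The space $H_l$ contains $f_k$ whenever $k_3=l$. The corresponding numbers $k\cdot\omega$ include the dense set $l\alpha_3+\Z\alpha_1+\Z$. By Lemma \ref{lem.positive}, the countably many sets $\{\rho_k>0\}$ with $k_3=l$ cover $\R^*$. Hence the maximal spectral type of $H_l$ is Lebesgue for every $l\neq0$. Thus $L^2_0(\mu)$ contains infinitely many pairwise orthogonal cyclic spaces of Lebesgue type, and the theorem follows. \hfill$\Box$

\section{Infinite multiplicity without a free variable}\label{sec.more}

\subsection{A general criterion. Proof of Theorem \ref{main} for $d=3$}

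The case $d=3$ follows from Proposition \ref{prop.stretch} and the next result. As in \cite{FFK}, we bound the multiplicity from below by exhibiting almost orthogonal vectors in the spectral fibers. Here they are obtained by multiplying one function by the almost invariant characters $e_{p\nu_m}$.

\begin{theorem}\label{thm.criterion}
If $d\geq 3$ and $(\omega,g)$ has alternating stretch, then the flow of $\omega/g$ has Lebesgue spectrum with infinite multiplicity.
\end{theorem}

\begin{proof}
For a fixed $p\in\Z$ and for $m\geq N$, let
$$I_{p,m}(t,\lambda)=\int e_{p\nu_m}(x)\,w(x+t\omega)\,w(x)\,e(-\lambda\tau_t(x))\,dx .$$
We claim that $I_{p,m}$ satisfies the bound \eqref{eq.decay} with constants independent of $m$. For $p=0$ this is Proposition \ref{prop.decay}. Let $p\neq0$, $\lambda\in K$ and $t_n\leq|t|\leq t_{n+1}$ with $n\geq N$. By \eqref{eq.truncate}, it is enough to bound $\int e_{p\nu_m}A\,e(-\lambda\tau_t)\,dx$.
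\begin{itemize}
\item If $m\leq n+1$, then (S2) shows that $e_{p\nu_m}A$ also satisfies \eqref{eq.amplitude}. The argument of Section \ref{sec.ibp} applies to it without change.
\item If $m\geq n+2$, some coordinate of $p\nu_m$ is at least $q_{n+2}/d$ in absolute value. All first partial derivatives of $A\,e(-\lambda\tau_t)$ are $O(q_{n+1}^{3/2}+|t|)=O(t_{n+1})$. Integrating the character by parts once in that coordinate gives the bound $Ct_{n+1}/q_{n+2}\leq C|t|^{-3}$.
\end{itemize}
This proves the claim.

Fix $\lambda_0\in\R^*$ and an integer $M\geq1$. By Lemma \ref{lem.positive} there is $k$ with $\rho_k(\lambda_0)>0$. Put $u_p=e_{k+p\nu_m}w$ for $1\leq p\leq M$. Then
$$c_{u_p,u_{p'}}(t,\lambda)=e\big(t(k+p\nu_m)\cdot\omega\big)\,I_{p-p',m}(t,\lambda).$$
As $m\to\infty$ we have $\nu_m\cdot\omega\to0$, and $I_{p-p',m}\to0$ pointwise for $p\neq p'$ by the Riemann--Lebesgue lemma. By the claim and dominated convergence, the matrix $\big(\rho_{u_p,u_{p'}}(\lambda_0)\big)_{p,p'}$ tends to $\rho_k(\lambda_0)\,\mathrm{Id}$. Fix $m$ for which it is invertible. By Lemma \ref{lem.density} it is continuous in $\lambda$, so it is invertible on a neighborhood $V\subset\R^*$ of $\lambda_0$.

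By Corollary \ref{cor.ac} and the spectral theorem, $L^2_0(\mu)$ is a direct integral $\int^\oplus\mathcal H_\lambda\,d\lambda$, on which $T^t$ acts as multiplication by $e(\lambda t)$. For almost every $\lambda$, the above matrix of densities is the Gram matrix of the components in $\mathcal H_\lambda$ of the zero mean parts of $u_1/g,\ldots,u_M/g$. So $\dim\mathcal H_\lambda\geq M$ almost everywhere on $V$. Countably many such neighborhoods cover $\R^*$, and $M$ is arbitrary. Hence $\dim\mathcal H_\lambda=\infty$ for Lebesgue almost every $\lambda$.
\end{proof}

\subsection{The flows of Abdedou, Fayad and Kessi}

We finally recover Theorem 2 of \cite{AFK}, which we state with its four sequences of denominators merged into one. The symbols $j(n),p_n,q_n,a_n,\nu_n$ now take new values. Let $\alpha\in(0,1)^4$ have irrational coordinates, let $j(n)\in\{1,2,3,4\}$ be congruent to $n$ modulo $4$, and let $p_n/q_n$ be the $\lceil n/4\rceil$-th convergent of $\alpha_{j(n)}$.

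\begin{corollary}
Assume that $q_{n+1}\geq e^{\lceil n/4\rceil q_n}$ for all $n\geq1$, and let $n_0\geq1$. Then the special flow over the translation by $\alpha$ with ceiling function
$$\varphi(x)=1+\sum_{n\geq n_0}e^{-q_n}\cos(2\pi q_nx_{j(n)})$$
has Lebesgue spectrum with infinite multiplicity.
\end{corollary}

\begin{proof}
Put $\omega=(\alpha,1)$, $a_n=e^{-q_n}$, $\nu_n\cdot x=q_nx_{j(n)}-p_nx_5$ and $\eta_n=\nu_n\cdot\omega$. The standard inequalities for convergents read $1/(2q_{n+4})\leq|\eta_n|\leq1/q_{n+4}$. Together with the growth assumption, they give (S1) and (S2).

The coordinates of $\omega$ are rationally independent. Indeed, suppose that $k\cdot\omega=0$ with $k\in\Z^5$, and define $\omega^{(n)}$ by replacing $\alpha_{j(m)}$ with $p_m/q_m$ for $n\leq m\leq n+3$. Then $k\cdot\omega^{(n)}$ is $O(1/q_{n+4})$ and is an integer multiple of $1/(q_n\cdots q_{n+3})$, so it vanishes for large $n$. As $\omega^{(n)}$ and $\omega^{(n+1)}$ differ exactly in the coordinate $j(n)$, we get $k_{j(n)}=0$ for all large $n$, and so $k=0$.

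Following \cite{F,AFK}, set
$$g=1+\operatorname{Re}\sum_{n\geq n_0}a_n\beta_ne_{\nu_n},\qquad \beta_n=\frac{2\pi i\eta_n}{e(\eta_n)-1}=1+O(|\eta_n|).$$
This smooth function is strictly positive, because $|\beta_n|\leq\pi/2$ and $\frac\pi2\sum_{q\geq1}e^{-q}<1$. The return time of the flow of $\omega/g$ to $\{x_5=0\}$ is $\tau_1(x_1,\ldots,x_4,0)=\varphi(x_1,\ldots,x_4)$. So this flow is isomorphic to the special flow.

It remains to check (S3). Let $t_n\leq|t|\leq t_{n+1}$. Only the terms of $g$ of index $m\equiv n \pmod 4$ contribute to $\partial_{x_{j(n)}}\tau_t$. Those with $m<n$ have $|\eta_m|\geq1/(2q_n)$, so together they contribute $O(q_n)=O(a_n|t|)$. Those with $m>n$ contribute $O(|t|\sum_{m>n}a_mq_m)=O(a_n|t|)$. Using (S2) for the term $m=n$, we obtain
$$\partial_{x_{j(n)}}\tau_t(x)=-2\pi a_nq_n\,t\,\sin(2\pi\nu_n\cdot x)+O(a_n|t|).$$
This implies (S3) for large $n$, and Theorem \ref{thm.criterion} applies.
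\end{proof}

\end{document}
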